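\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\widehat{\mathbb C}}
\newcommand{\TT}{\mathcal T}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\hgt}{ht}

\title[The growth constant for surface subgroups]{The Growth Constant for Surface Subgroups of Cusped Hyperbolic 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a cusped hyperbolic $3$-manifold. We prove that the number of closed quasi-Fuchsian surface subgroups of genus at most $g$ is $((C(M)+o(1))g)^{2g}$, with the same constant $C(M)>0$ for conjugacy and for commensurability classes. This is the cusped three-dimensional case of a conjecture of Han, Rao and Wan. We also show that $C(M)\le K/(1+\sys(M))$ for an absolute constant $K$. In every dimension we give an upper bound $(Kg)^{2g}$, for large $g$, in which $K$ depends only on the dimension.
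\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Main Results}
Let $M=\HH^3/\Gamma$ be \emph{cusped}: $\Gamma<\mathrm{PSL}(2,\mathbb C)$ is a torsion-free lattice that is not cocompact. All surface subgroups in this paper are fundamental groups of closed orientable surfaces of genus at least $2$. We write $s(g,M)$ for the number of conjugacy classes of quasi-Fuchsian (QF) surface subgroups of genus at most $g$. We write $n(g,M)$ for the number that remain when commensurable subgroups are also identified.

Han--Rao--Wan \cite[Theorem 1.1]{HRW} proved that
\[
(C_2g)^{2g}\le n(g,M)\le s(g,M)\le (C_1g)^{2g}
\]
for large $g$, with positive constants depending on $M$. They conjectured that a single constant governs both counts \cite[Conjecture 1.4]{HRW}. We prove this.

\begin{theorem}\label{main}
For every cusped hyperbolic $3$-manifold $M$ there is a constant $C(M)\in(0,\infty)$ such that
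\[
\lim_{g\to\infty}\frac1g\sqrt[2g]{n(g,M)}=\lim_{g\to\infty}\frac1g\sqrt[2g]{s(g,M)}=C(M).
\]
\end{theorem}

The constant $C_1$ of \cite{HRW} depends on the volume of a compact core and on the length $\sys(M)$ of a shortest closed geodesic. Our second result removes both dependences. For a general finite-volume hyperbolic manifold, let $s(g,M)$ count the surface subgroups without parabolics. For cusped $3$-manifolds these are exactly the QF ones.

\begin{theorem}\label{upper}
For each $n\ge3$ there is a constant $K_n$ such that every finite-volume hyperbolic $n$-manifold $M$ satisfies $s(g,M)\le (K_ng)^{2g}$ for all $g\ge g_0(M)$. Moreover, there is an absolute constant $K$ such that every cusped hyperbolic $3$-manifold satisfies
\[
C(M)\le \frac{K}{1+\sys(M)} .
\]
\end{theorem}

In particular, $C(M)$ tends to $0$ along every exhausting tower of regular finite covers. So the lower constant $C_2$ cannot be made independent of $M$.

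\subsection*{Related Results}
Masters \cite{Mas} began the asymptotic count of immersed surfaces. For closed $3$-manifolds, Kahn--Markovi\'c \cite{KM} obtained two-sided bounds $(cg)^{2g}$ and conjectured that the growth constant exists. Their lower bound and that of \cite{HRW} come from covers of two fixed surfaces, counted by M\"uller--Puchta \cite{MP}. The resulting constant depends on the genus of those surfaces and is unrelated to the constant in the upper bound. Nearly Fuchsian surfaces are counted in \cite{CMN,KMS}.

Several ideas below are borrowed. Our count of embedded graphs refines \cite[Lemma 2.2]{KM}. The combination arguments follow Maskit \cite{Mk}, Gitik \cite{Gi} and Baker--Cooper \cite{BC}. We extract a surface from the boundary of a combined group, as is done in \cite{CF}. Our wheels are modelled on the hamster wheels of Kahn--Wright \cite{KW}. Counting gluings with prescribed local statistics is the computation behind Bowen's $f$-invariant \cite{Bo}. Cutting a surface along a sparse graph and closing it at small cost appears, for covers of a surface, in Lazarovich--Levit--Minsky \cite{LLM}.

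\subsection*{Proof Outline}
For Theorem \ref{main} we start from one large genus at which the upper limit is nearly attained, and build almost as many surfaces, on the exponential scale, in all much larger genera.

We represent a QF group $H$ by a component $\Omega$ of its domain of discontinuity and divide $\Omega/H$ into cells by a local rule. We cut along a sparse graph, so that the remaining cells form trees whose paths are uniform quasi-geodesics. Cells from different surfaces can then be reglued in any way that respects finitely many colors. The resulting boundary is closed up at a cost proportional to its length. Finally, an area comparison shows that few gluings give the same subgroup.

The cusps cause two difficulties. First, a surface may enter them in arbitrarily large discs, which can carry a positive fraction of its area. We never cut such a disc. We keep it as one cell, so there are infinitely many shapes of cells, and we control the paths through it by projection to its horosphere. Second, neither regluing nor closing up may create a parabolic element.

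\subsection*{Future Work}
The conjecture of \cite{HRW} is stated in all dimensions. For $n\ge4$ we prove only the upper bound in Theorem \ref{upper}, since our proof that the limit exists uses the planar domain $\Omega$. We also do not compute $C(M)$ for any $M$.

\subsection*{Organization}
Section \ref{sec:upper} proves Theorem \ref{upper}. Section \ref{sec:close} closes up surfaces with boundary. Section \ref{sec:cut} constructs the cells and the cuts. Section \ref{sec:lower} proves Theorem \ref{main}.

\section{The Upper Bound}\label{sec:upper}

In this section $K$ denotes a constant depending at most on the dimension, and $K_M$ one depending on $M$. Both may change from line to line. A \emph{map} is a connected graph in a closed oriented surface whose faces are discs, up to homeomorphism.

\begin{lemma}\label{maps}
Let $g\ge2$ and $j\ge0$. At most $K^E(2g)^{2g-j/3}$ maps of genus $g$ with at most $E$ edges contain $j$ disjoint, essential, pairwise non-homotopic simple cycles.
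\end{lemma}

\begin{proof}
Choose a spanning tree, and then a spanning tree of the dual graph among the remaining edges. This leaves $2g\le E$ edges, which we call \emph{leftover} edges. There are at most $K^E$ rooted plane trees with $4g$ free half-edges, and at most $(4g)^{2g}$ pairings of these half-edges. The other edges are disjoint chords of a polygon. Hence there are at most $K^E(2g)^{2g}$ rooted maps, for every $g\ge0$.

Now cut along the $j$ cycles and fill the holes with discs. We get maps of genera $g_i$ with at most $2E$ edges in total. Let $p$ be the number of positive $g_i$, and let $b$ be the first Betti number of the graph dual to the cycles. Then $g=b+\sum g_i$. The dual graph has $j-b+1$ vertices, and those of genus zero have valence at least $3$. Therefore $j\le 2p+3b$.

Mark an edge on each hole, and root each piece at the hole facing its parent in a spanning tree of the dual graph. The sizes, genera, marks and gluings along this tree cost a factor $K^E$. The other $b$ gluings cost at most $(2b)^b$. Since $\prod_{g_i>0}2g_i\le4^g$, the total is at most
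\[
K^E(2g)^b\max\prod_{g_i>0}(2g_i)^{2g_i}\le K^E(2g)^{2g-b-p}\le K^E(2g)^{2g-j/3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Let $H$ be a genus $g$ surface subgroup without parabolics. Represent it by a pleated map $f\colon S\to M$. This is a $1$-Lipschitz map from a hyperbolic surface, so $\sys(S)\ge\sys(M)$.

Let $\mu<1/3$ be at most one hundredth of the Margulis constant. Call a point \emph{thick} if it lies on no essential loop shorter than $10\mu$. Triangulate $S$ using a net whose spacing is proportional to the minimum of $\mu$ and the injectivity radius. We get at most $K_Mg$ triangles of diameter at most $\mu$. At most $Kg$ of them have a vertex with thick image in $M$.

Let $G_0$ be the graph spanned by the vertices with thick image. A component of $S\setminus G_0$ is a triangle or maps into one Margulis tube or cusp. It therefore carries a trivial or cyclic subgroup of $H$.

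The essential boundary circles of a regular neighborhood of $G_0$ cut $S$ into pieces. Each piece is a component of the neighborhood or of its complement, with discs attached. Those of the second kind are annuli. Let $G$ be the union of the components of $G_0$ that carry noncyclic subgroups. Then $S\setminus G$ consists of discs and of $j\le3g$ essential annuli with pairwise non-homotopic cores. In the universal cover, both ends of such an annulus map close to the tube preserved by its core.

Cross each annulus by an edge path, and let $\ell_1,\dots,\ell_j$ be the numbers of edges in these paths. Then $\sum\ell_i\le K_Mg$. Regard each path as two edges and attach a core loop at its midpoint. This extends $G$ to a map with at most $Kg$ edges and with $j$ cycles as in Lemma \ref{maps}.

Fix a maximal $\mu$-separated set of thick points of $M$. It is finite, and its preimage in $\HH^n$ is $\mu$-separated. Move the image of each vertex of $G$ to a nearest point of this net. Given one end of a lifted edge of $G$, there are at most $K$ choices for the other. For the $i$th crossing path there are at most $K_M(\ell_i+1)$ choices, because both ends lie within $K_M$ of the axis of one tube. These choices and one initial point determine $H$ up to conjugacy. We have
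\[
\sum_{\ell_1+\dots+\ell_j\le K_Mg}\ \prod_i(\ell_i+1)\le\binom{K_Mg+2j}{2j}\le K_M^{\,j}e^{g}.
\]
The number of conjugacy classes is thus at most $\sum_jK^g(2g)^{2g-j/3}K_M^{\,j+1}$. For large $g$ this is at most $(Kg)^{2g}$. Summing over the genus proves the first assertion.

For the second, let $n=3$. We may assume that $\sys(M)$ exceeds a large absolute constant. Then there are no tubes, so $j=0$ and $G$ is a map. Call a net point \emph{heavy} if more than $\delta g$ half-edges of $G$ start over it. There are at most $K/\delta$ heavy points. Take $\delta=10K/\sys(M)$.

A connected graph on heavy points, with edges of length at most $1$, has fundamental group generated by loops shorter than $\sys(M)/2$. For any two such generators $a,b$, none of $a,b,ab,ab^{-1}$ is loxodromic. If $a$ and $b$ were parabolics with different fixed points, then $ab^{\pm1}$ would have traces $2\pm z$ with $z\neq0$, and one of them would be loxodromic. So the graph carries a parabolic or trivial group. Since $H$ has no parabolics, every cycle of the subgraph of $G$ over the heavy points is null-homotopic in $S$.

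Choose a spanning tree of $G$ that extends a spanning forest of this subgraph. Every leftover edge then has an endpoint that is not heavy. Record the tree, its free half-edges and all their images, at cost $K_MK^g$. Each leftover edge is now determined by one of at most $\delta g$ half-edges. This gives at most $K_MK^g(\delta g)^{2g}$ classes, so $\limsup_g s(g,M)^{1/2g}/g\le K/\sys(M)$.
\end{proof}

\section{Closing Up Projective Surfaces}\label{sec:close}

From now on $M$ is a cusped $3$-manifold, and $K$ may depend on $M$. We write $\Lambda(G)$ and $\Omega(G)$ for the limit set and the domain of discontinuity of $G$. We use the following known results.

\begin{itemize}
\item[(A)] Every round annulus in $\CC$ contains the limit set of a QF subgroup of $\Gamma$ that separates its boundary circles \cite[Theorem 1.1]{CF}.
\item[(B)] A product of finitely many finitely generated subgroups of $\Gamma$ is closed in the profinite topology \cite[Theorem 2.2]{MM}.
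\item[(C)] A finitely generated subgroup of $\Gamma$ without parabolics is convex cocompact, by tameness and the covering theorem \cite{Ag,CG,Ca}. The intersection of two such subgroups $F,F'$ is another one, with limit set $\Lambda(F)\cap\Lambda(F')$ \cite{SS}.
\item[(D)] In $S_m$ the equation $[a_1,b_1]\cdots[a_h,b_h]=\sigma$ has $(m!)^{2h-1}\sum_\chi\chi(\sigma)\chi(1)^{1-2h}$ solutions, and $\sum_\chi\chi(1)^{-2}\to2$ as $m\to\infty$ \cite[Theorem 1.1 and Section 3]{LS}. So there are at least $(m!)^{2h-1}$ solutions if $h\ge2$, $\sigma$ is even and $m$ is large. For every $m$, each even permutation is a commutator.
\end{itemize}

\begin{defi}
A \emph{projective surface} is a compact oriented surface, possibly disconnected and with boundary, with charts in $\CC$ and transition maps in $\Gamma$. It is \emph{admissible} if each component has two properties. Every nontrivial loop has loxodromic holonomy, and the developing map is injective, even after a thin outer collar is added.
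\end{defi}

By (C), a closed connected admissible surface of genus at least $2$ is $\Omega/H$, where $H$ is QF and $\Omega$ is a component of $\Omega(H)$.

A \emph{periodic arc} with loxodromic \emph{generator} $u\in\Gamma$ is a smooth $u$-invariant line $b$ from the repelling to the attracting fixed point of $u$. It covers a simple closed curve in the torus $\Omega(\langle u\rangle)/\langle u\rangle$. The preimage of an annular neighborhood of this curve is a \emph{strip}. We write $-b$ for the reversed arc, with generator $u^{-1}$. The quotient $b/\langle u^k\rangle$ is a circle of \emph{degree} $k$ over $b$. Surfaces lie to the left of their oriented boundary.

\subsection{Thin QF Domains}

\begin{lemma}\label{cosets}
Let $F<\Gamma$ be convex cocompact, with finitely generated subgroups $A,A'$. Let $X$ be the union of the $A'$-translates of a compact subset of $\Omega(F)$. Let $W$ be an $A$-invariant neighborhood of $\Lambda(F)\setminus\Lambda(A)$. Then $g\overline X\subset W$ for all $g\in F$ outside finitely many double cosets $AgA'$.
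\end{lemma}

\begin{proof}
The inclusion depends only on the double coset. Fix $o\in\HH^3$, and let $g_i$ minimize the displacement of $o$ in distinct double cosets. Pass to a subsequence with $g_io\to\xi$ and $g_i^{-1}o\to\xi'$. The closure of a Dirichlet domain of a convex cocompact group misses its limit set. Hence $\xi\notin\Lambda(A)$ and $\xi'\notin\Lambda(A')$. As $\overline X\subset X\cup\Lambda(A')$, we get $\xi'\notin\overline X$. So $g_i\overline X\to\xi$, and $g_i\overline X\subset W$ for large $i$.
\end{proof}

\begin{prop}\label{thin}
Let $U$ be a strip about a periodic arc $b$ with generator $u$. Some QF subgroup $\Phi<\Gamma$ contains $u$ and has a component $\Omega_\Phi$ with $b\subset\Omega_\Phi\subset U$.
\end{prop}

\begin{proof}
Choose closed round discs $\Delta_i\subset U$, $i\in\mathbb Z$, whose interiors cover $b$. Arrange that $u\Delta_i=\Delta_{i+p}$, that consecutive boundary circles cross, and that non-consecutive discs are disjoint. By (A), choose QF groups $F_i$, equivariantly under $u$, with limit sets $\Lambda_i\subset\operatorname{int}\Delta_i$ close to $\partial\Delta_i$. Then consecutive limit sets meet, and the small open discs they bound cover $b$. Put
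\[
A_i=F_i\cap F_{i+1},\qquad V_i^+=\overline{\textstyle\bigcup_{j\ge i}\Delta_j},\qquad V_i^-=\overline{\textstyle\bigcup_{j\le i}\Delta_j}.
\]

By (C), the compact sets $V_{i+2}^+$ and $V_{i-1}^-$ lie in $\Omega(A_i)$. Intersect all the $F_i$ with one finite-index normal subgroup of $\Gamma$, so that every nontrivial element of $A_i$ maps both sets into $\Delta_i\cap\Delta_{i+1}$. Then $\Lambda_{i+1}\cup V_{i+2}^+$ and $\Lambda_i\cup V_{i-1}^-$ have disjoint compact images in $\Omega(A_i)/A_i$. Enlarge these two images by thin closed neighborhoods of the images of $\Lambda_{i+1}$ and $\Lambda_i$ respectively. Their preimages $X_i^+$ and $X_i^-$ are disjoint and $A_i$-invariant, and
\begin{equation}\label{nest}
\overline{X_i^+}\subset V_{i+1}^+\subset X_{i-1}^+,\qquad \overline{X_i^-}\subset V_i^-\subset X_{i+1}^-.
\end{equation}

Consider the line of groups with vertex groups $F_i$ and edge groups $A_i$. Assign $X(e)=X_i^+$ to the edge $e$ from $i$ to $i+1$, and $X(\bar e)=X_i^-$ to its reverse. Let $e,e'$ leave the vertex $i$. By Lemma \ref{cosets}, $g\overline{X(e')}\subset X(\bar e)$ for $g\in F_i$ outside finitely many double cosets $A_egA_{e'}$. If $e\ne e'$, then \eqref{nest} gives the inclusion for the trivial double coset. By (B), we may intersect with a second finite-index normal subgroup that misses all the exceptional nontrivial double cosets.

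Now extend $X$ equivariantly to the Bass--Serre tree. Whenever $e'$ follows $e$ without backtracking,
\[
\overline{X(e')}\subset X(e),\qquad X(e)\cap\overline{X(\bar e)}=\varnothing .
\]
The semidirect product of the amalgam with $\langle u\rangle$ acts on this tree and is finitely generated. Let $G$ be its image in $\Gamma$. An element fixing a vertex is conjugate into some $F_i$. Suppose instead that it translates along consecutive edges $e,e'$. It maps $\overline{X(e')}$ into itself, and its inverse maps the disjoint compact set $\overline{X(\bar e)}$ into itself. In neither case is it parabolic, so $G$ is convex cocompact.

The set $\Lambda(G)$ is the closure of the union of the limit sets of the vertex groups. It is therefore connected, and by \eqref{nest} it lies in $\overline U$. The component $\Omega_0$ of $\Omega(G)$ containing $\CC\setminus\overline U$ is thus simply connected, and its stabilizer $\Phi$ is QF and contains $u$. The other component of $\Omega(\Phi)$ is $\CC\setminus\overline{\Omega}_0$. It lies in $U$ and contains the small discs bounded by the $\Lambda_i$.
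\end{proof}

We will glue by the following form of Klein--Maskit combination. Take projective surfaces with injective developing maps and loxodromic holonomy, and glue them along boundary arcs or essential boundary circles, called \emph{seams}. The universal cover is a tree of pieces. Suppose each developed seam extends equivariantly to a Jordan curve that separates the two adjacent pieces and meets them only in the seam. Each piece then sees an open disc behind each of its seams. Suppose these discs are disjoint for every piece, and have disjoint closures for at least one of the two pieces at each seam.

Then the discs along a path in the tree are nested, so the developing map is injective. An element translating the tree maps a closed disc into its interior, so it is loxodromic. To retain outer collars along the unglued boundary, we include them in the pieces.

\begin{lemma}\label{connector}
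For a periodic arc $b$ and a strip $U$ there is a connected admissible surface, called a \emph{connector}, bounded by circles of degree one over $b$ and $-b$, with the following property. Glue all boundary circles of some finite covers of connectors to matching boundary circles of admissible surfaces. If the outer collars of the latter contain the corresponding closed half-strips, the result is admissible.
\end{lemma}

\begin{proof}
Apply Proposition \ref{thin} to a thinner strip, and let $J=b\cup\partial U$. By Lemma \ref{cosets}, $gJ\cap J=\varnothing$ for $g\in\Phi$ outside finitely many double cosets of $\langle u\rangle$. By (B), after passing to a finite-index subgroup containing $u$, this holds for all $g\notin\langle u\rangle$. Then $b/\langle u\rangle$ embeds in $\Omega_\Phi/\Phi$. After a further double cover it is non-separating. Cut along it to obtain the connector.

At a seam, use the boundary of the half-strip that contains the lifted connector. The discs behind the seams of a lifted connector have disjoint closures, because their boundary curves are disjoint and each lies outside the other discs. For the other pieces, the discs are disjoint parts of the outer collar.
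\end{proof}

Write $b\to b'$ if some connected admissible surface has exactly two boundary circles, of equal degree over $-b$ and $b'$. Cyclic covers multiply this degree by any integer. By Lemma \ref{connector}, the relation is transitive.

\subsection{Wheels}
Fix a closed connected admissible surface $Y$ and a smooth curve separating it into parts $Y^+$ and $Y^-$ of genus at least $3$. Let $\partial Y^+$ lift to the periodic arc $\beta$ with generator $y$. Let $E$ be a small round disc centered on $\beta$ that embeds in $Y$.

Let $P$ be admissible. Divide some of its boundary circles into $W$ smooth arcs in all, at points whose developed images have trivial stabilizers. For each such point $v$ choose, equivariantly under $\Gamma$, a small round disc $D_v$ about $v$. Choose also $\tau_v\in\Gamma$ mapping $\CC\setminus\operatorname{int}E$ into the interior of $D_v$.

In the annulus $D_v\cap\tau_vE$ draw two disjoint \emph{connecting arcs}. The first smoothly continues the arc arriving at $v$ to the point where $\tau_v\beta$ leaves $\tau_vE$. The second leads from the point where $\tau_v\beta$ enters $\tau_vE$ to the arc leaving $v$. Replace $P\cap D_v$ by the band to the left of the connecting arcs.

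Let $\pi$ send each of the $W$ arcs to the next one on $\partial P$. Let $\sigma$ be any permutation of the arcs with the same sign as $\pi$. By (D) there is a connected cover of $Y^+$ of degree $W$ with boundary monodromy $\sigma\pi^{-1}$. Remove from it the $W$ lifts of the half-disc $E\cap Y^+$, and glue it to the $W$ bands by the maps $\tau_v$. We call this \emph{attaching a wheel}. Combination along the circles $\tau_v\partial E$ shows that the result is admissible.

The new boundary follows an arc $e$, then a lift of $\partial Y^+$, then $\sigma(e)$, and so on. Suppose a $k$-cycle of $\sigma$ consists of translates of one arc $e$ from $v$ to $v'$, all with the same connecting arcs. Then the new circle has degree $k$ over a periodic arc $b_e$ with generator
\[
u_e=\tau_{v'}\,y\,\tau_v^{-1}.
\]
We may equally use $Y^-$, with $-\beta$ and $y^{-1}$ in place of $\beta$ and $y$.

\begin{lemma}\label{cobordism}
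Any two periodic arcs $b,b'$ with the same generator satisfy $b\to b'$. If $\bar e$ is the reverse of $e$, then $b_e\to-b_{\bar e}$, for any choice of connecting arcs.
\end{lemma}

\begin{proof}
If $b$ and $b'$ are disjoint, use the annulus between them. Isotopic curves on a torus are joined by a sequence in which consecutive curves are disjoint. So transitivity settles the isotopic case.

In general, the two curves differ up to isotopy by a power of the Dehn twist about a circle separating the fixed points of the generator $u$. After replacing $u$ by $u^2$, this power is even, say $2k$. We may assume that the twist is supported away from a disc $D_v$ with $v\in b$.

Take a thin annulus on the left of $b$ and attach $Y^+$ at the single point $v$. Take a thin annulus on the right of $b'$ and attach $Y^-$ at $v$. This gives $b\to c$ and $c'\to b'$, where $c$ and $c'$ have the same generator. With the same connecting arcs, they differ by $2k$ twists about the core of the annulus between $D_v$ and $uD_v$. Twisting both connecting arcs once changes $c'$ by a twist about $\partial D_v$ and a twist of the same handedness about $\partial(uD_v)$. These are two twists about that core. So we can make $c'$ isotopic to $c$, and $b\to b'$ follows.

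For the second assertion, take two copies of a thin bigon along $e$. Attach a wheel made from $Y^-$, with $\sigma$ exchanging corresponding sides. Both $\sigma$ and $\pi$ are even. The two new boundary circles have degree $2$ over arcs with generators $u_e^{-1}$ and $u_{\bar e}^{-1}$. Apply the first assertion at both ends.
\end{proof}

\subsection{Counting the Closed Surfaces}
Let $\mathcal A$ be a set of smooth oriented compact arcs in $\CC$, closed under reversal and consisting of finitely many $\Gamma$-orbits. Assume that the endpoints have trivial stabilizers, and fix equivariant neighborhoods of the arcs.

We call a projective surface $P$ \emph{$\mathcal A$-bounded} if each component has loxodromic holonomy, injective developing map, and nonempty boundary made of arcs of $\mathcal A$ meeting at nonzero angles. We also require that non-consecutive arcs in the developed boundary have disjoint neighborhoods. The \emph{type} of a boundary arc is the $\Gamma$-orbit of the triple formed by the arc and its two neighbors.

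There are finitely many types. Hence such surfaces are admissible, and the discs $D_v$, the connecting arcs and the outer collars can be chosen once for all of them.

We call $P$ \emph{balanced} if its boundary arcs are divided into pairs of classes as follows. Each class has a single type. The two classes of the $i$th pair have the same size $W_i$ and consist of translates of mutually reverse arcs. No pair of types is used twice.

\begin{prop}\label{closing}
There are $q_0,K$ depending only on $\mathcal A$ and $Y^\pm$ with the following property. Let $P$ be $\mathcal A$-bounded and balanced, with $W$ boundary arcs. Suppose that $\chi(P)$ is even and that $q_0$ divides every $W_i$. Then $P$, altered only in the discs $D_v$, extends to a closed connected admissible surface $\Sigma$ in at least
\[
K^{-W}W^{\chi(P)-\chi(\Sigma)}
\]
ways. The added pieces cover finitely many fixed surfaces, including $Y^+$. Ways are counted as covers and gluings, up to isomorphisms fixing $P$. The number $\chi(P)-\chi(\Sigma)$ is a fixed linear function of the $W_i$ and lies between $W$ and $KW$.
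\end{prop}

\begin{proof}
Let $\sigma$ permute each class in one cycle. Its cycles come in pairs of equal length, so $\sigma$ is even. The number of boundary circles of $P$ has the parity of $\chi(P)$, and $W$ is even, so $\pi$ is even too. We repeatedly use $k!\ge W^ke^{-W}$. There are at least $K^{-W}W^W$ choices of $\sigma$, and the $W$ seams of the wheel lower the Euler characteristic by $W$.

To obtain a connected cover of $Y^+$, send the first generator to a $W$-cycle, choose the second freely, and apply (D) to the other handles. This gives at least $(W!)^{-\chi(Y^+)}/W$ wheels.

For the $i$th pair of classes, take the surface realizing $b_e\to-b_{\bar e}$. Attach to both of its ends cyclic covers of connectors thin enough for the fixed collars. The result $Q_i$ has genus at least $2$ and two boundary circles of some degree $k_i$. Let $q_0$ be a large multiple of all the $k_i$, and put $m_i=W_i/k_i$.

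Join the two circles belonging to the pair by a cover of $Q_i$ of degree $m_i$. There are $m_i!$ choices of transport along an arc joining the ends of $Q_i$. The handles must then realize a prescribed product of two $m_i$-cycles, which is even. By (D) there are at least $(m_i!)^{-\chi(Q_i)}$ choices in all.

The closed surface is connected because the wheel is, and admissible by Lemma \ref{connector}. Multiplying the counts gives the bound, since
\[
\chi(P)-\chi(\Sigma)=W-W\chi(Y^+)-\textstyle\sum_i m_i\chi(Q_i).\qedhere
\]
\end{proof}

\section{Cutting QF Surfaces}\label{sec:cut}

A \emph{pair} $(H,\Omega)$ consists of a QF subgroup $H<\Gamma$ and a component $\Omega$ of $\Omega(H)$. Its \emph{size} is $\nu=-\chi(\Omega/H)=2g-2$. We count pairs up to conjugacy. Let $a(\nu)$ be the number of size $\nu$, and put
\[
c=\limsup_{\nu\to\infty}\bigl(a(\nu)/\nu!\bigr)^{1/\nu}.
\]
Then $0<c<\infty$ by \cite[Theorem 1.1]{HRW}. Stirling's formula gives
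\begin{equation}\label{limsup}
\limsup_{g\to\infty}\frac1g\sqrt[2g]{s(g,M)}\le\frac{2c}{e}.
\end{equation}
A set of pairs is \emph{negligible} if, for every $\kappa>0$, it has at most $\kappa^\nu\nu!$ members of each large size $\nu$.

\subsection{A Canonical Cell Decomposition}
Let $\rho$ be the Poincar\'e metric of $\Omega$, which we use for all distances in $\Omega$. Let $f$ be the nearest point retraction from $\Omega$ to the convex hull of $\Lambda=\partial\Omega$. We recall its properties from \cite{KP,EMM,BrC}.

The map $f$ is $2$-Lipschitz. At $z$, the visual metric from $f(z)$ lies between $\rho$ and $2\rho$. The hemisphere about $z$ seen from $f(z)$ is contained in $\Omega$. It is the unique round disc in $\Omega$ with least Poincar\'e density at $z$. The point $f(z)$ lies in the convex hull of the points where the boundary of this disc meets $\Lambda$; we call this hull the \emph{face} at $z$.

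Fix a $\Gamma$-invariant family of disjoint closed horoballs, one at each parabolic point. Let $\hgt(x)$ be the distance from $x$ to the complement of their union, and put $\hgt(z)=\hgt(f(z))$.

\begin{lemma}\label{height}
For $t>0$ the set $\{z\in\Omega:\hgt(z)<t\}$ is connected. Each of its points is joined within it to height $0$ by a path of length at most $t+1$. There is an absolute constant $s$ such that, if $\hgt(z)=0$, every half-plane at distance $10$ from $z$ contains a point of height $0$ within $s$ of $z$.
\end{lemma}

\begin{proof}
Normalize a horoball as $B=\{x_3\ge1\}$. Some ray from $f(z)$ to an ideal vertex of the face at $z$ starts horizontally or downwards. Along this ray $x_3$ decreases, by a factor of at least $\cosh\ell$ after length $\ell$. The normals to the face lift the ray to a proper path in $\Omega$ that starts at $z$ and has speed at most $1$. This gives the descending paths.

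It also shows that the set of points mapped to height at least $t$ in $B$ has no bounded complementary component. These sets are disjoint and locally finite, and they are compact because $H$ is convex cocompact. If a closed subset of the plane separates two points, then one of its components does \cite[Chapter V]{Ne}. Connectedness follows.

Suppose no $s$ exists. Then larger and larger parts of such half-planes map into a single horoball. Normalize it as $B$, with $f(z)$ in a fixed compact set. The Riemann maps $\phi$ centered at $z$ subconverge to a univalent meromorphic function. Where $f$ takes values in $B$ we have $\rho\le2|dw|$, and hence $|1/\phi'(\zeta)|\le1-|\zeta|^2$. In the limit, the holomorphic function $1/\phi'$ tends to $0$ along a boundary arc. It must vanish identically, which is impossible.
\end{proof}

Put $t_0=2s+1$. Choose $o\in\HH^3$ outside the horoballs, and $K_0$ with $d(x,\Gamma o)<\hgt(x)+K_0$ for all $x$. Cover $\CC$ by finitely many small open round discs in distinct $\Gamma$-orbits, whose circles avoid all fixed points of nontrivial elements. Let $\mathcal D$ be the set of their translates. The translate $D$ of an initial disc by $\gamma$ has \emph{position} $x_D=\gamma o$. Define
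\[
\psi_\Omega(D)=\inf_{z\in D\cap\Omega}\max\{\hgt(z),\ d(f(z),x_D)-K_0\}.
\]
We take the initial discs so small that $\psi_\Omega(D)<t_0+3$ forces $\overline D$ to lie in $\Omega$ and to have diameter at most $1$.

For $t\in[t_0,t_0+1]$, consider the discs that are maximal under inclusion among those with $\psi_\Omega<t$. Let $\TT_t(\Omega)$ be the graph formed by their boundary circles. An edge $e$ inherits the position $x_e$ of its disc. The closed complementary regions in $\Omega$ are the \emph{cells}.

\begin{prop}\label{cells}
The following hold, with constants independent of the pair and of $t$.
\begin{enumerate}
\item The edges of all these graphs lie in finitely many $\Gamma$-orbits, and a unit ball in $\Omega$ meets at most $K$ edges. The cells are Jordan discs, and $\TT_t(\Omega)/H$ is a map with at most $K\nu$ edges.
\item If a cell $P$ has more than $K$ edges, then all their positions lie within $K$ of the boundary of one horoball $B_P$.
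\item A ball of radius $r$ in $\TT_t(\Omega)$ has at least $\lambda^r/K$ vertices, where $\lambda>1$.
\end{enumerate}
\end{prop}

\begin{proof}
A disc with $\psi_\Omega<t_0+3$ that passes near $z$ has position near $f(z)$. This gives the first sentence of (1). The surface $\Omega/H$ has area $2\pi\nu$ and systole at least $\sys(M)/2$, which bounds the number of edges.

The chosen discs cover the connected set $\{\hgt<t\}$, and each of them meets it. Two maximal discs that overlap have circles crossing at two points. So the graph is connected and has no cut point. Its quotient carries all of $H$, so the complementary regions are discs. This proves (1).

A cell either lies in a chosen disc, or lies outside all of them and is mapped by $f$ into one horoball. This proves (2).

For (3), first descend to height $0$. From there grow a binary tree: at each node, use Lemma \ref{height} to choose children in the half-planes at angles $\pm\pi/3$ from the forward direction. The segments have lengths between $10$ and $s$ and meet at angles close to $2\pi/3$. So distinct nodes are more than $5$ apart. The tree has height at most $2s<t$ and is therefore covered by chosen discs. Its $2^k$ nodes at depth $k$ give distinct vertices at graph distance at most $K(k+1)$.
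\end{proof}

\begin{lemma}\label{loops}
Fix $t$, $\ell$ and $\delta>0$. Outside a negligible set of pairs, at most $\delta\nu$ edges of $\TT_t(\Omega)/H$ lie on essential closed paths of length at most $\ell$.
\end{lemma}

\begin{proof}
Otherwise bounded valence gives a number proportional to $\nu$ of disjoint essential simple cycles of length at most $\ell$. Each homotopy class contains boundedly many of them, since they stay near a closed geodesic of bounded length. A pair is determined by its map and the $\Gamma$-orbits of its oriented edges. Now apply Lemma \ref{maps}.
\end{proof}

\subsection{Sparse Cuts}
Fix $\Gamma$-invariantly an orientation of every possible edge, and an ordering of the possible edges at every vertex. Let $Z_0\subset\TT_t(\Omega)/H$ be a connected subgraph containing an essential cycle. The \emph{level} of a vertex is its graph distance to $Z_0$. At a vertex of positive level, the first edge leading to a lower level is its \emph{descending edge}.

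\begin{defi}
A \emph{cut} is a choice of $Z_0$ and of a subgraph $Z\supset Z_0$ that contains the descending edges of its own vertices. An edge outside $Z$ is a \emph{slit} if it is descending, and a \emph{port} otherwise.
\end{defi}

In $\Omega$, the cells joined across ports form a forest, because each vertex is joined to infinity through slits and lifts of $Z$. To \emph{close} a port is to add it to $Z$, together with the descending paths from its endpoints.

A \emph{walk} with $k$ steps is a sequence $e_0,P_1,e_1,\dots,P_k,e_k$. Here $P_1,\dots,P_k$ is a path without backtracking in the forest, $e_1,\dots,e_{k-1}$ are the ports it crosses, and $e_0,e_k$ are any edges of $P_1,P_k$. We put $x_i=x_{e_i}$ and call $d(x_{i-1},x_i)$ the length of the $i$th step. We write $(x|y)_z$ for the Gromov product in $\HH^3$.

\begin{prop}\label{cut}
For every $\epsilon>0$ there are $r_0\ge2$ and $A$ with the following property. For every $t$ and $R$, each pair outside a negligible set has a cut with levels at most $r_0$ and with at most $\epsilon\nu/\log(r_0+1)$ edges, in which every walk of at most $R$ steps satisfies
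\begin{equation}\label{gromov}
(x_0|x_k)_{x_i}\le A\qquad(0<i<k).
\end{equation}
\end{prop}

\begin{proof}
\emph{The graph $Z_0$.} Take a maximal set of vertices at mutual distances greater than $2r$. By Proposition \ref{cells}(3) and Lemma \ref{loops}, it has at most $K\lambda^{-r}\nu$ members. Connect them by paths of length at most $4r+1$ along a spanning tree. Attach an essential cycle of length $O(\log\nu)$, which exists by the same growth bound. The result $Z_0$ has at most $Kr\lambda^{-r}\nu$ edges, and the levels are at most $r_0=2r$. For large $r$ this uses less than half of the allowed edges.

Closing a port costs at most $2r_0+1$ edges. So we can afford to close $Kp\nu$ ports, for a small $p>0$ depending only on $\epsilon$.

\emph{Separating the big cells.} Call a cell \emph{big} if it has more than $1/p$ edges. There are at most $Kp\nu$ big cells modulo $H$. The $j$ big cells belonging to one horoball can be separated in the forest by $j-1$ ports. Since $H$ acts freely on the horoballs, closing $Kp\nu$ ports ensures:
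\begin{itemize}
\item[(S)] No walk meets two big cells with the same horoball.
\end{itemize}
Normalize a horoball as $B=\{x_3\ge1\}$ and write $x_i=(z_i,h_i)$, so that $h_i\le1$. Every step that does not cross a big cell of $B$ satisfies
\begin{equation}\label{step}
|z_i-z_{i-1}|\le K_p\bigl(\sqrt{h_{i-1}}+\sqrt{h_i}\bigr).
\end{equation}
Indeed, either the step has length bounded in terms of $p$, or both ends lie near a horoball of Euclidean diameter at most $1$.

\emph{Removing the slow walks.} Put $\eta=p/4$. Call a walk \emph{slow} if $L\le k\le R$ and $d(x_0,x_k)<\eta k$, where $L\ge2$ is to be chosen. By (S) and \eqref{step}, a very long step forces the endpoints of a walk of at most $R$ steps far apart. So the steps of slow walks are bounded in terms of $p$ and $R$. If a slow walk crosses two $H$-equivalent ports, that port therefore lies on an essential closed path of bounded length. By Lemma \ref{loops} we may close all such ports.

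Next close each port of $\Omega/H$ independently with probability $p$. A walk is determined by its first and last edges up to four choices. So there are at most $K\nu e^{2\eta k}$ slow walks of $k$ steps modulo $H$, and each survives with probability at most $(1-p)^{k-1}$. For large $L$, independent of $R$, the expected number of survivors is at most $p\nu$. Closing one port on each survivor, we find that $Kp\nu$ closures suffice to ensure:
\begin{itemize}
\item[(F)] Every walk with $L\le k\le R$ has $d(x_0,x_k)\ge\eta k$.
\end{itemize}

\emph{Proof of \eqref{gromov}.} Consider a walk of at most $R$ steps that meets no big cell of $B$. Let $\Delta$ be the Euclidean diameter of $\{z_i\}$. The points with $h_i\ge e^{-j}$ lie within $2j+2\log(\Delta+2)$ of one another. By (F), there are at most $L+1+(2j+2\log(\Delta+2))/\eta$ of them. Summing \eqref{step} over the ranges $e^{-j}\le h_i\le e^{1-j}$ gives $\Delta\le K'\log(\Delta+2)$, where $K'$ depends only on $M$, $p$ and $L$. Thus $\Delta$ is bounded independently of $R$.

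Now take any walk of at most $R$ steps. If its $i$th step is longer than a large constant $\ell_*$, that step crosses a big cell, with horoball $B$ say. By (S) and the previous paragraph, $|z_0-z_{i-1}|$ and $|z_k-z_i|$ are bounded. Meanwhile $|z_i-z_{i-1}|$ is large and $h_{i-1},h_i\ge1/K$. Hence the geodesic $[x_0,x_k]$ passes within a bounded distance of both $x_{i-1}$ and $x_i$.

Between such steps the walk has steps of length at most $\ell_*$, so by (F) it is a uniform quasi-geodesic there. By the Morse lemma, every $x_i$ lies within some distance $A$ of $[x_0,x_k]$, with $A$ independent of $R$. This implies \eqref{gromov}.
\end{proof}

\section{The Lower Bound}\label{sec:lower}

\subsection{Regluing the Cells}
Consider pairs with cuts as in Proposition \ref{cut}. For a cell $P$ and an edge $e$ of $P$, the \emph{tag} records:
\begin{itemize}
\item the side of $e$ on which $P$ lies;
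\item whether $e$ is a port, a slit or an edge of $Z$;
\item the levels of the endpoints of $e$, and whether they lie in $Z$;
\item the horoball $B_P$, if the positions of $P$ have diameter greater than $R$.
\end{itemize}
For large $R$, this horoball is determined by the edges of $P$.

A walk is \emph{short} if it has at most $R$ steps, each of length at most $R$. The \emph{color} of a port is the $\Gamma$-orbit of the set of tagged short walks starting there. There are finitely many colors. A \emph{colored cell} is the $\Gamma$-orbit of a cell with its tags and the colors of its ports. There may be infinitely many colored cells.

Take a finite list of colored cells, each with a \emph{source}, that is, a cut pair in which it occurs. A \emph{gluing} is a bijection, for each color, between the left and the right sides of ports of that color. It defines a finite graph of cells. The universal cover of a component is a tree of cells, which develops into $\CC$. Each developed cell $P$ comes with a translate $\Omega_P$ of its source domain.

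\begin{lemma}\label{walks}
Given $A$ and $r_1\ge1$, the following hold in every such tree when $R$ is large.
\begin{enumerate}
\item The tagged short walks with first cell $P$ are exactly those in $\Omega_P$.
\item If a walk is not short, then the $2r_1$-neighborhoods of $e_0$ in $\Omega_{P_1}$ and of $e_k$ in $\Omega_{P_k}$ are disjoint.
\item Nontrivial deck transformations have loxodromic holonomy.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows by induction on the number of steps. The first step is read from $P$. The continuations beyond the port $e_1$ are, by induction, those in the source of the next cell. The color of $e_1$ identifies them with the continuations in $\Omega_P$.

Choose $D$ large in terms of $A$ and $r_1$. Let $m-2$ bound the number of possible edges with positions in a ball of radius $D$. Take $R$ much larger than $D$ and $m$. Given a walk, put $i_0=0$, and let $i_{j+1}$ be the first index after $i_j$ with $d(x_{i_j},x_{i_{j+1}})>D$. This divides the walk into blocks, the last possibly incomplete. In a block, all steps except the last have length at most $2D$. By (1) the ports crossed by a short walk are distinct arcs, so a block has at most $m$ steps.

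We claim that
\begin{equation}\label{local}
(x_{i_{j-1}}|x_l)_{x_{i_j}}\le A+3
\end{equation}
for every $l$ in the block following $i_j$. If the step ending at $i_j$ is longer than $R$, first replace $x_{i_{j-1}}$ by $x_{i_j-1}$. We are left with a walk of at most $2m$ steps, in which only the two end steps can be longer than $R$.

Replace each long end step by a step of length zero in the same cell. The resulting short walk occurs in a source. There, by the tags, the end cell again has diameter greater than $R$ and has the same horoball. So it admits an end step longer than $R/2$. Two points near a horosphere, both at distance at least $R/2$ from a third such point, have Gromov product at least $R/4-K$ there.

We have now made at most three replacements of an endpoint. Each new endpoint has Gromov product at least $R/4-D-K$ with the old one at $x_{i_j}$. The final walk lies in a source and satisfies \eqref{gromov}. Since $\HH^3$ is $1$-hyperbolic, \eqref{local} follows.

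As $D$ is much larger than $A$, the usual induction for broken geodesics gives $d(x_0,x_k)\ge k/m-D-1$. This proves (3). If the walk is not short, then $i_1$ exists, and the same induction gives $(x_{i_1}|x_k)_{x_0}\ge D-A-5$.

The point $x_{i_1}$ is a position in $\Omega_{P_1}$, or has Gromov product at least $D$ with one. All these positions lie within $K$ of the convex hull of $\partial\Omega_{P_1}$. Thus $x_k$ is far from $x_0$, and from $x_0$ it is seen within angle $Ke^{A-D}$ of $\partial\Omega_{P_1}$. On the other hand, the visual distance from $\partial\Omega_{P_1}$ to the $2r_1$-neighborhood of $e_0$ is bounded below in terms of $r_1$. For large $D$, this neighborhood therefore lies on the $x_0$ side of the plane bisecting $[x_0,x_k]$. By symmetry the other neighborhood lies on the other side. This proves (2).
\end{proof}

Choose, equivariantly and once and for all, a tiny round disc about every possible vertex and a much thinner band along every possible edge. Choose the corners of the bands to have trivial stabilizers. For a cut $Z$, its discs and bands form a regular neighborhood $N(Z)$. The corners divide their boundaries into arcs. These arcs form a set $\mathcal A$ as in Section \ref{sec:close}, depending only on $M$. Give them neighborhoods so small that disjoint arcs occurring in one source have disjoint neighborhoods. To \emph{trim} a cell is to remove from it the interior of $N(Z)$.

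\begin{prop}\label{reglue}
For every gluing, the trimmed cells form an $\mathcal A$-bounded surface $P_0$. Its Euler characteristic is the number of cells minus the number of ports. Its boundary arcs have the same types as in their sources. If a point $z$ of a cell $P$ is more than $r_1+2$ from the cut in $\Omega_P$, then the developed image of $P_0$ contains the ball $B_{\Omega_P}(z,r_1)$.
\end{prop}

\begin{proof}
By Lemma \ref{walks}(2), two edges of the tree of cells that meet in $\CC$ are joined by a short walk. The same holds in each tree of a source, which is itself a gluing. By Lemma \ref{walks}(1), the corners of cells at any point of $\partial P$ are therefore exactly those of the source tree containing $P$. In particular, the two sides of every slit fit together.

The union of the boundaries of the cells is connected, and it cannot enter the interior of a cell from a boundary point. So the cells have disjoint interiors, and the trimmed cells form an embedded surface. By the levels, its slits form finite trees, each attached to the boundary at one point. The complement of the slits retracts to the tree of cells. The surface is thus simply connected, and its quotient has the stated Euler characteristic. The statements about boundary arcs and holonomy follow from Lemma \ref{walks}.

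Finally, the ball either lies in $P$ or meets an edge of $P$. In the second case, every edge of the tree that comes close to the ball is reached by a short walk. There are finitely many such edges, they occur in $\Omega_P$, and none belongs to the cut. So the developed surface meets the ball in a nonempty open and closed set.
\end{proof}

\subsection{Counting the Gluings}
The next lemma fixes one of our constants.

\begin{lemma}\label{continuity}
For every $\delta>0$ there is $r>20$ with the following property. Let $\Omega,\Omega'$ be Jordan domains with $B_\Omega(z,r)\subset\Omega'$ and $\rho'(z)\ge(1-1/r)\rho(z)$. Then on $B_\Omega(z,20)$ we have $\rho/2\le\rho'\le2\rho$, and the two nearest point retractions are within $\delta$ of each other.
\end{lemma}

\begin{proof}
Consider a sequence with $r\to\infty$. Normalize by M\"obius maps so that the Riemann maps $\phi$ of $\Omega$ centered at $z$ converge to a univalent function. Let $\tilde\phi$ be those of $\Omega'$. By the Schwarz lemma, $\tilde\phi^{-1}\phi$ converges to the identity after rotations. So both sequences of domains have the same Carath\'eodory limit. The Poincar\'e metrics converge. So do the retractions, by uniqueness of the extremal round disc at each point.
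\end{proof}

Fix a small $\delta>0$ and take $r$ from Lemma \ref{continuity}. Choose $r_1\ge r$ with $\coth^2(r_1/2)\le1+\delta/r$. Take $\epsilon<\delta$ sufficiently small in terms of $\delta$ and $r_1$. Then take $r_0,A$ from Proposition \ref{cut} and $R$ from Lemma \ref{walks}. Last, choose a large $\nu$ with $a(\nu)\ge(c\nu/e)^\nu e^{-\epsilon\nu}$. The constants $K$ do not depend on these choices.

For each pair of size $\nu$, choose $t\in(t_0+3\delta\mathbb Z)\cap[t_0,t_0+1]$ such that at most $K\delta\nu$ orbits of discs under $H$ have $|\psi_\Omega(D)-t|\le\delta$. Call these discs \emph{borderline}. Discard a negligible set of pairs, and choose a cut for each of the others. Record:
\begin{itemize}
\item the value $t$, the number $m$ of cells and the number $w\le\epsilon\nu$ of edges of $Z$;
\item the number $k_\kappa$ of ports of each color $\kappa$;
\item for each pair of types, the number $w_i$ of arcs of the discs and bands whose two sides have those types.
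\end{itemize}
These data take polynomially many values in $\nu$. So they are constant on a family $\mathcal F$ with
\begin{equation}\label{family}
|\mathcal F|\ge(c\nu/e)^\nu e^{-2\epsilon\nu}.
\end{equation}

Put $\nu_0=\sum_\kappa k_\kappa-m$. There is one slit for each vertex outside $Z$, so $-\chi(Z)=\nu-\nu_0$. This number lies between $0$ and $w$. Let $\mathcal L$ be the set of ordered lists of $m$ colored cells obtained by numbering the cells of a member of $\mathcal F$. We claim that
\begin{equation}\label{lists}
|\mathcal F|\,\frac{m!}{m}\le|\mathcal L|\ \prod_\kappa k_\kappa!\ \cdot16^w\,w^{\nu-\nu_0+1}.
\end{equation}
Automorphisms act freely on cells, so each member has at least $m!/m$ numberings. Given the list, we first glue the ports, which determines the gluing of the slits. Choose a spanning tree of $Z$. There are at most $4^w$ ways to say which sides belong to it, and at most $w^{\nu-\nu_0+1}$ ways to glue the other edges. The surface is now cut only along a tree. So the remaining gluing is one of at most $4^w$ non-crossing pairings. This proves \eqref{lists}.

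Let $q$ be a large multiple of $2q_0$. Concatenate $q$ lists from $\mathcal L$, choose a source in $\mathcal F$ for each, and glue the ports. This can be done in $|\mathcal L|^q\prod_\kappa(qk_\kappa)!$ ways, and gives $\chi(P_0)=-q\nu_0$. Add the discs and bands of the $q$ sources as $j$ separate components. The union is balanced, with $W_i=qw_i$, and has even Euler characteristic. It has $W$ boundary arcs, where $qw\le W\le Kqw$ and $j\le W$.

Close it up by Proposition \ref{closing}. We get $\Sigma=\Omega'/H'$ of a size $N$ that is proportional to $q$ and satisfies $|N-q\nu|\le Kqw$.

Draw on $\Sigma$ what remains of the edges of the cells, all the seams, and the lifts of fixed cell structures on the attached surfaces. Name each edge by its origin. We obtain a connected \emph{named graph} with at most $KN$ vertices. Its vertex stars lie in finitely many $\Gamma$-orbits depending only on $M$, and we may assume its vertices have trivial stabilizers.

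The named graph determines the cells, the covers and all the gluings. Given also the levels of the vertices on the cut, it determines every level, since the level elsewhere is one more than the least neighboring level. It then determines the slits, the tags and, by Lemma \ref{walks}(1), the colors. So each surface with a named graph arises at most $(qm)!\,j!\,(r_0+1)^{2qw}$ times. The number $\mathcal N$ of surfaces with named graphs therefore satisfies
\[
\mathcal N\ge|\mathcal L|^q\,\frac{\prod_\kappa(qk_\kappa)!}{(qm)!}\cdot\frac{K^{-W}W^{N-q\nu_0+j}}{j!}\,e^{-2\epsilon q\nu}.
\]
The number of colors is independent of $\nu$. So for large $\nu$, Stirling's formula gives
\[
\frac{\prod_\kappa(qk_\kappa)!}{(qm)!}\ge q^{q\nu_0}\Bigl(\frac{\prod_\kappa k_\kappa!}{m!}\Bigr)^qe^{-\epsilon q\nu}.
\]
Also $W^j\ge j!$ and $N\ge q\nu_0$. With \eqref{lists} and \eqref{family} we obtain
\begin{equation}\label{named}
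\begin{aligned}
\mathcal N&\ge|\mathcal F|^q\,q^N\,w^{N-q\nu}e^{-K\epsilon N}\\
&\ge(c/e)^{q\nu}(q\nu)^N(w/\nu)^{N-q\nu}e^{-K\epsilon N}
\ \ge\ (cN/e)^Ne^{-K\epsilon\log(1/\epsilon)N}.
\end{aligned}
\end{equation}

\subsection{Recovering the Graph from the Subgroup}

\begin{lemma}\label{recover}
For large $q$, each pair $(H',\Omega')$ carries at most $e^{K\delta\log(1/\delta)N}$ of these named graphs.
\end{lemma}

\begin{proof}
Let $\rho'$ be the Poincar\'e metric of $\Omega'$. On each cell, let $\rho$ be the metric of its source. The cells have total $\rho$-area $2\pi q\nu$, and $\Sigma$ has $\rho'$-area $2\pi N$.

Let $G$ be the set of points of cells that are more than $r_1+2$ from the cut in their source. By Proposition \ref{reglue} and the Schwarz lemma, $\rho'^2\le(1+\delta/r)\rho^2$ on $G$.

Each edge of the named graph, and each point of an attached piece, has a neighborhood of definite size that develops into $\Omega'$. This follows from Lemma \ref{walks} and the fixed collars. Hence $\rho'\le K\rho$ on the cells, and the rest of $\Sigma$ has $\rho'$-area at most $KW$. So $\Sigma\setminus G$ has $\rho'$-area at most $Ke^{r_1}\epsilon N$. By our choice of $\epsilon$,
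\[
\int_G\bigl((1+\delta/r)\rho^2-\rho'^2\bigr)\le K\delta N/r .
\]
The integrand is nonnegative. So the part of $G$ where $\rho'<(1-1/r)\rho$ has $\rho$-area at most $K\delta N$.

Each corner of a cell has $\rho$-area at least $1/K$ within distance $1$ of its vertex, and these sets have bounded overlap. Hence all but $K\delta N$ vertices of the named graph lie within $1$ of a point $z\in G$ with two properties. Lemma \ref{continuity} applies at $z$ to the source domain $\Omega$ and to $\Omega'$, and no borderline disc meets $B_\Omega(z,5)$.

Suppose a disc meets $B_\Omega(z,5)$ and has $\psi_\Omega<t$ or $\psi_{\Omega'}<t$. Then it lies in $B_\Omega(z,20)$, and its two values of $\psi$ differ by at most $\delta$. It is not borderline, so both values are less than $t$. Thus at all but $K\delta N$ vertices, the named graph has the same star as $\TT_t(\Omega')$. The latter graph depends only on $\Omega'$ and $t$.

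Start at one such vertex, for which there are $KN$ choices, and explore the named graph one vertex at a time. It suffices to specify the at most $K\delta N$ times at which the star is exceptional, and one of $K$ possible stars at each of those times. This gives the bound.
\end{proof}

By \eqref{named} and Lemma \ref{recover}, we have constructed at least
\begin{equation}\label{pairs}
(cN/e)^N\,e^{-K\delta\log(1/\delta)N}
\end{equation}
pairs of size $N$, for all large $N$ in an arithmetic progression.

\subsection{Counting Maximal Pairs}
Call $(H,\Omega)$ \emph{maximal} if $H$ is the full stabilizer $\widehat H$ of $\Omega$ in $\Gamma$. In general $(\widehat H,\Omega)$ is a pair, and $H$ has finite index in $\widehat H$. Commensurable groups have the same limit set, so a commensurability class contains at most two maximal pairs.

\begin{proof}[Proof of Theorem \ref{main}]
By (D), a surface group of Euler characteristic $-\nu$ has at most $Kk(k!)^\nu$ subgroups of index $k$. Consider the non-maximal pairs of size $N$ for which $\widehat H$ has size greater than $\nu_*$. Since $a(\nu)\le(K\nu)^\nu$, their number is at most
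\[
\sum_{\nu_*<\nu\le N/2}(K\nu)^\nu\,KN\,(N/\nu)^N\le K^NN^N\nu_*^{-N/2}.
\]
Fix $\nu_*$, depending only on $M$, so that this is at most $(cN/10)^N$.

There are finitely many pairs of size at most $\nu_*$, and their convex hulls have bounded height. Choose a loxodromic $\gamma\in\Gamma$ whose axis reaches a greater height. No nontrivial power of $\gamma$ is conjugate into one of these groups.

The proof of Lemma \ref{connector} gives a closed admissible surface on which $\gamma$ is a non-separating simple curve. Pass to a cyclic cover of genus at least $6$ to which this curve lifts. Use it as the surface $Y$ of Section \ref{sec:close}, with $\gamma$ in $Y^+$. This choice depends only on $M$, so it can be made before $\delta$ is chosen.

Every surface $\Sigma$ constructed above contains a finite cover of $Y^+$, up to removal of boundary half-discs. Its group therefore contains a conjugate of a power of $\gamma$, and its maximal pair has size greater than $\nu_*$. So for small $\delta$ and large $N$, at least half of the pairs counted in \eqref{pairs} are maximal.

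Given $g$, let $N$ be the largest member of the arithmetic progression with $N\le2g-2$. Then $N=2g-O(1)$, and
\[
\liminf_{g\to\infty}\frac1g\sqrt[2g]{n(g,M)}\ge\frac{2c}{e}\,e^{-K\delta\log(1/\delta)}.
\]
Let $\delta\to0$. Together with \eqref{limsup} and $n(g,M)\le s(g,M)$, this proves the theorem with $C(M)=2c/e$.
\end{proof}

\end{document}
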